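\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ind}{\mathbf{1}}
\def\eps{\varepsilon}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}

\begin{document}
\title{The consistent maximal displacement of log-correlated fields along an arbitrary curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a log-correlated Gaussian field, such as the planar Gaussian free field, viewed as a family of Brownian motions indexed by the points of space. We ask how far below a given curve the best of these paths must fall. For every curve, with no regularity assumption and over a finite or infinite time horizon, we determine this consistent maximal displacement up to an error with uniform exponential tails. The answer involves only the probability that one three-dimensional Brownian motion stays in a ball of varying radius, and it is the same for branching Brownian motion. It gives a necessary and sufficient condition for some path to stay above a translate of the curve forever. For the free field and for star-scale invariant fields, we also identify the limiting fluctuations. Along any sequence of curves whose early constraints become negligible, they are given by a Gumbel law shifted by the logarithm of the critical chaos. For curves of finite energy the formula reduces to a differential equation, from which we find the critical curve to every order in iterated logarithms.
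\end{abstract}

{\small MSC: Primary 60G70; Secondary 60G15, 60G60, 60J80

Keywords: Consistent maximal displacement, Gaussian free field, log-correlated field, branching Brownian motion, critical Gaussian multiplicative chaos}

\section{Introduction}

In branching Brownian motion (BBM), particles perform independent standard Brownian motions and split in two at rate one. Bramson \cite{Bramson} located the highest particle at time $t$ at $\sqrt2 t-\frac{3}{2\sqrt2}\log t+O(1)$, and Lalley and Sellke \cite{LS} showed that its fluctuations converge to a randomly shifted Gumbel law. This picture is now known to be universal. Tightness of the recentred maximum was proved for the discrete Gaussian free field by Bramson and Zeitouni \cite{BZ} and for continuous log-correlated fields by Acosta \cite{Acosta}. Convergence in law was proved in \cite{BDZ,DRZ,Madaule}.

Asking a whole trajectory to remain high is a different problem, which goes back to Kesten \cite{Kesten}. The consistent maximal displacement is the least distance by which a trajectory must fall below the line $s\mapsto\sqrt2 s$ before time $t$. It is of order $t^{1/3}$, as shown for branching random walks in \cite{FZ,FHS}. For BBM it equals $(3\pi^2t)^{1/3}/\sqrt2$ up to a tight error \cite{BBS,Roberts}, and the error converges in law \cite{MS}. Berestycki, Liu, Mallein and Schweinsberg \cite{BLMS} obtained tightness for the line of slope $\sqrt2+\eps$ when $\eps^2t$ is bounded, and found a phase transition at times of order $\eps^{-3/2}$. Curved barriers were treated to first order by Mallein \cite{Mallein}. Over an infinite horizon, Jaffuel \cite{Jaffuel} found the critical constant $a_c$ for curves of the form $\sqrt2t-at^{1/3}$, in the setting of branching random walks, and left open the problem of finding a necessary and sufficient condition for a general curve. Roberts \cite{Roberts} showed that BBM can follow the critical curve, even after it is raised by a term of order $t^{1/3}/\log^2t$. On trees there is also the abstract capacity criterion of Lyons \cite{Lyons}, which requires minimizing an energy over all laws on path space.

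All of these results on trajectories use the branching property. We are not aware of a counterpart for log-correlated fields, even at first order. In this paper we solve the problem for such fields, and for every curve.

Let $(X_t(x))$, $t\ge0$, $x\in[0,1]^d$, be a continuous centred Gaussian process. Put $t_{xy}=d\log(1/\|x-y\|)$, where $\|\cdot\|$ is the supremum norm. This number plays the role of the time at which two particles split. We call $X$ a \emph{log-correlated field} if there are $K\ge1$ and $\alpha\in(0,1]$ such that, for all $x$ and $y$:
\begin{itemize}
\item[(A1)] $|\mathrm{Cov}(X_s(x),X_t(y))-s\wedge t|\le Ke^{-\alpha(t_{xy}-s\wedge t)}$ whenever $s\wedge t\le t_{xy}$.
\item[(A2)] The increments of $X(x)$ after time $t_{xy}+K$ are independent of $\{X_s(y):|s-t_{xy}|\ge K\}$.
\end{itemize}
Taking $x=y$ in (A1) shows that each path $X(x)$ is a standard Brownian motion. Time is normalized so that all constants agree with those of BBM. There are two main examples.

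\emph{Star-scale invariant fields.} These are defined for $x\in\R^d$ by
\begin{equation}\label{star}
\mathrm{Cov}(X_s(x),X_t(y))=\int_0^{s\wedge t}\varrho\big(e^{r/d}(x-y)\big)\,dr,
\end{equation}
where $\varrho$ is smooth, radial, nonnegative, positive definite and compactly supported, with $\varrho(0)=1$. Both assumptions are immediate.

\emph{The Gaussian free field.} Let $\Phi$ be a planar free field, with covariance $-\log|x-y|$ plus a harmonic term, on a domain containing $[-4,5]^2$. Let $\Phi_r(x)$ be its average over the circle of radius $r$ around $x$, and set
\begin{equation}\label{gff}
X_t(x)=\sqrt2\,\big(\Phi_{4e^{-t/2}}(x)-\Phi_4(x)\big).
\end{equation}
The average of $-\log|\cdot-z|$ over that circle is $-\log\max\{r,|x-z|\}$. This gives (A1) with $\alpha=1/2$. It also gives (A2), because for $r'<r$ it shows that $\Phi_{r'}(x)-\Phi_r(x)$ is uncorrelated with the average over any circle avoiding the open disc of radius $r$ around $x$.

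We use the same notation for BBM started from one particle at the origin. In that case $x$ ranges over the compact space of infinite lines of descent.

Write $V_t(x)=\sqrt2t-X_t(x)$. A \emph{barrier} is any function $f:[0,\infty)\to(-\infty,\infty]$ that is not identically infinite. Its consistent maximal displacement is
\[
\cL(f)=\min_x\,\sup_{t\ge0}\,\big(V_t(x)-f(t)\big).
\]
Thus $\cL(f)\le\lambda$ exactly when some path stays above the curve $t\mapsto\sqrt2t-f(t)-\lambda$. For BBM, this is the survival of the process started from $\lambda$ and killed below $\sqrt2t-f(t)$. No constraint is imposed where $f=\infty$, so finite horizons are included.

Let $W$ be a three-dimensional Brownian motion, started from the origin under $\bP$, and let $R=|W|$. For a function $L:[0,\infty)\to[0,\infty]$, define
\[
S_t(L)=\{R_s\le L(s)\text{ for all }s\le t\},\qquad J_t(L)=-\frac1{\sqrt2}\log\bP(S_t(L)).
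\]
We say that $L$ is \emph{admissible} for $f$ if $L(t)+J_t(L)\le f(t)$ for all $t\geq 0$, and we set
\begin{equation}\label{Lambda}
\Lambda(f)=\inf\{\lambda\in\R:\text{some $L$ is admissible for }\lambda+f\}.
\end{equation}

\begin{Theo}\label{tight}
Let $X$ be a log-correlated field or BBM. There are $c,C>0$, depending only on $d$, $K$ and $\alpha$, such that the following holds for every barrier $f$. If $\Lambda(f)=\infty$, then $\cL(f)=\infty$ almost surely. Otherwise, for all $z\ge0$,
\begin{equation}\label{tails}
P\big(\cL(f)\le\Lambda(f)-z\big)\le C(1+z)e^{-\sqrt2z},\qquad
P\big(\cL(f)>\Lambda(f)+z\big)\le Ce^{-cz}.
\end{equation}
\end{Theo}

In particular, some path stays above a translate of $\sqrt2t-f(t)$ forever if and only if $\Lambda(f)<\infty$. This is a condition of the kind that Jaffuel asked for. At the other extreme, suppose $f(T)=0$ and $f=\infty$ elsewhere. Then $\Lambda(f)=\frac3{2\sqrt2}\log T+O(1)$ for $T\ge 1$, and we recover the tightness of the maximum.

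Our second result shows that the limit law of the maximum is universal among barriers as well. Let $\cZ$ be the critical Gaussian multiplicative chaos of the field \cite{DRSV,JSW}. Its construction is recalled in Section \ref{seclimit}.

\begin{Theo}\label{limit}
Let $X$ be given by \eqref{star} or \eqref{gff}. Let $f_n$ be barriers with $\Lambda(f_n)<\infty$ such that
\begin{equation}\label{recede}
\lim_{n\to\infty}\Big(\Lambda(f_n)+\inf_{t\le s}f_n(t)\Big)=\infty\qquad\text{for every }s>0.
\end{equation}
Then there are numbers $\lambda_n=\Lambda(f_n)+O(1)$ such that, for all $z\in\R$,
\[
\lim_{n\to\infty}P\big(\cL(f_n)-\lambda_n>z\big)=E\Big[\exp\Big(-e^{\sqrt2z}\cZ([0,1]^d)\Big)\Big].
\]
\end{Theo}

Condition \eqref{recede} says only that the constraints imposed during a bounded initial period become negligible. We do not identify the bounded term in $\lambda_n$.

The functional $\Lambda$ is explicit for barriers of finite energy. Let $\omega=2^{-3/4}\pi$ and $\kappa=3/(2\sqrt2)$.

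\begin{Theo}\label{ode}
Let $0<T\le\infty$. Suppose $f$ is locally absolutely continuous on $[0,T]$ and infinite afterwards, with $f(0)=0$ and $\cE=\int_0^Tf'(t)^2dt<\infty$. Let $\bar L(f)$ be the infimum of those $\lambda>3$ for which the solution of
\begin{equation}\label{eqode}
\Big(1-\frac\kappa L\Big)L'=f'-\frac{\omega^2}{L^2},\qquad L(0)=\lambda,
\end{equation}
exceeds $3$ at all finite times $t\le T$. Then, for a universal constant $C$,
\[
\bar L(f)-C(1+\cE)\le\Lambda(f)\le\bar L(f)+C(1+\cE).
\]
\end{Theo}

For $f(s)=-\eps s$ on $[0,t]$ we have $\cE=\eps^2t$, and \eqref{eqode} is the equation satisfied by the curve $H_\eps$ of \cite{BLMS}. So the main theorem of \cite{BLMS} is a special case of Theorems \ref{tight} and \ref{ode}, and the same phase transition occurs in every log-correlated field.

Over an infinite horizon, let $a_c=3^{4/3}\pi^{2/3}2^{-7/6}$ and $\Pi_k(t)=\log t\,\log_2t\cdots\log_kt$, where $\log_k$ is the $k$-fold iterated logarithm.

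\begin{Cor}\label{critical}
Let $X$ be a log-correlated field or BBM, let $k\ge1$ and $\theta\in\R$, and let $f$ be a smooth function such that, for large $t$,
\[
f(t)=a_ct^{1/3}\Big(1-\frac1{\Pi_1(t)^2}-\dots-\frac1{\Pi_{k-1}(t)^2}-\frac\theta{\Pi_k(t)^2}\Big).
\]
Then almost surely $\cL(f)<\infty$ if $\theta\le1$, and $\cL(f)=\infty$ if $\theta>1$.
\end{Cor}

This shows that the correction found by Roberts has the right order. For the free field, it refines the description of the thickest points given by Hu, Miller and Peres \cite{HMP}. For example, almost surely
\[
\min_{x}\ \limsup_{r\to0}\ \frac{2\log(1/r)-\Phi_r(x)}{(\log(1/r))^{1/3}}=\Big(\frac{9\pi}4\Big)^{2/3}.
\]

\subsection{Main ingredients of the proof}

We call a function on $[0,\infty)$ \emph{discrete} if it is finite on a nonempty finite set and equal to $+\infty$ elsewhere. Since the constants in Theorem \ref{tight} do not depend on $f$, a compactness argument reduces the theorem to discrete barriers. These can be compared with barriers of the form $L+J(L)$, which are the subject of the next two propositions. In both, $b$ is a large universal constant, $L\ge b$ is discrete, $F=\{L<\infty\}$ and $T=\max F$. The constants $c$ and $C$ do not depend on $L$.

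\begin{Prop}\label{first}
If $L(T)=b$, then for all $z\ge0$,
\[
P\big(\exists x:V_t(x)\le L(t)+J_t(L)-z\text{ for all }t\in F\big)\le C(1+z)e^{-\sqrt2z}.
\]
\end{Prop}

\begin{Prop}\label{second}
We have $P\big(\exists x:V_t(x)\le L(t)+J_t(L)+C\text{ for all }t\in F\big)\ge c$.
\end{Prop}

As in \cite{Kesten,BBS,BLMS,Roberts}, we add a second boundary, which we call the wall, and estimate two moments. For a rough barrier there is no formula for the density between the boundaries, and we use convexity instead. We cut time into blocks on which the confined process $R$ has a well-defined scale $\ell_k$. Each perturbation that we need changes the confinement probability by a factor $\exp(O(\sum_k1/\ell_k))$. Widening the ball by a constant $a$ gains a factor $\exp(ca\sum_k1/\ell_k)$. So a bounded shift of the barrier absorbs all the errors, however many blocks there are.

Theorem \ref{limit} is deduced from the uniformity in Theorem \ref{tight}, without further estimates involving the barrier. We pass to a subsequential limit, in which nearly optimal points form a point process. Its truncated intensity turns out to be a bounded space-time harmonic function of $R$, and is therefore constant. Conditioning on the coarse scales follows \cite{LS}, extracting subsequential extremal processes follows Biskup and Louidor \cite{BL}, and identifying a chaos by a first moment computation is in the spirit of Shamov \cite{Shamov}.

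\subsection{Heuristic derivation of $\Lambda(f)$}

Discard the paths $V(x)$ that cross $\lambda+f$. Let $h(t)$ be the lowest level that the remaining paths can reach at time $t$, and put $L=\lambda+f-h$. The analogue of the derivative martingale gives each remaining path the weight $(V_t-h(t))e^{-\sqrt2(V_t-h(t))}$. This weight turns $V-h$ into a three-dimensional Bessel process, if we neglect the drift caused by the motion of $h$. The total weight therefore has mean about $e^{\sqrt2h(t)}\bP(S_t(L))$. The front sits where this mean is of order one, which gives $h(t)=J_t(L)$, or $L+J(L)=\lambda+f$. Some path should survive as long as this equation can be solved. One-dimensional equations with the same logarithmic feedback were studied by Nadtochiy and Shkolnikov \cite{NS} in another context.

\subsection{Organization of the paper}

Section \ref{secone} concerns a single Brownian motion and constructs the wall. Section \ref{secmom} transfers these estimates to the field and proves Propositions \ref{first} and \ref{second}. The theorems and the corollary are proved in Section \ref{secmain}. The positive constants $c$ and $C$ may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$.

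\section{Brownian motion with killing at a spherical boundary}\label{secone}

In this section, constants are universal. In particular they do not depend on $b\geq 100$, until $b$ is fixed in Section \ref{secwall}. We write $\bP_r$ for the law of $W$ started from a point of norm $r$.

\subsection{Convexity and correlation inequalities}

A \emph{tube} is an event $E=\{R_{t_i}\le r_i,\ 1\le i\le n\}$ with all $r_i>0$. Pr\'ekopa's theorem \cite{Prekopa} states that marginals of log-concave functions are log-concave. Since an even log-concave function is nonincreasing along rays, it implies the first two of the following facts.
\begin{itemize}
\item[(T1)] The function $(r_1,\dots,r_n)\mapsto\log\bP(E)$ is concave.
\item[(T2)] For every deterministic path $\varphi$, we have Anderson's inequality $\bP(W+\varphi\in E)\le\bP(E)$. The function $r\mapsto\bP_r(E)$ is nonincreasing. Under $\bP$, the density of $W_t$ on the event $E$ is radial and nonincreasing for $t>0$. Consequently
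\begin{equation}\label{doubling}
\bP(E,\,R_t\le ur)\le u^3\,\bP(E,\,R_t\le r)\qquad(u\ge1,\ r>0).
\end{equation}
\item[(T3)] Under $\bP_r$ and under $\bP_r(\,\cdot\mid E)$, decreasing events depending on finitely many values of $R$ are positively correlated. By monotone limits, one of the events may also be $\{\min_IR<a\}$ for a compact interval $I$.
\end{itemize}
Fact (T3) is the FKG inequality for totally positive densities \cite{KR}. It applies because the transition density of $R$ is totally positive of order two \cite{KM}, and restriction to a product set preserves this property.

\begin{Lemma}\label{incr}
Let $E$ be a tube. Let $\Delta_1,\dots,\Delta_n$ be the increments of $W$ over non-overlapping intervals of lengths at most $v_1,\dots,v_n$, and let $\theta_j\in[0,1/4]$. For every $r\ge0$,
\[
\bE_r\Big[\exp\Big(\sum_j\theta_j|\Delta_j|^2/v_j\Big);E\Big]\le\exp\Big(6\sum_j\theta_j\Big)\bP(E).
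\]
\end{Lemma}

\begin{proof}
Let $Y$ be a linear function of the increments. By the Cameron--Martin formula, $\bE_r[e^Y;E]=\bE[e^Y]\,\bP(W+\varphi\in E)$ for a deterministic path $\varphi$. By (T2), this is at most $\bE[e^Y]\bP(E)$. Now $e^{\theta|y|^2}$ is the mean of $e^{\sqrt{2\theta}N\cdot y}$ for a standard Gaussian vector $N$. So the exponential in the statement is a mixture of functions $e^Y$, and it obeys the same inequality. Its mean is at most $\prod_j(1-2\theta_j)^{-3/2}\le\exp(6\sum_j\theta_j)$.
\end{proof}

\subsection{Estimating the density on the local scale}

Fix a discrete $L\ge b$, with $F$ and $T$ as above. Define the local scale $\ell$ by
\[
\ell(t)^2=\min\Big\{b^2+t,\ \min_{s\in F}\big(L(s)^2+|t-s|\big)\Big\}.
\]
Then $b\le\ell\le L$, $\ell(0)=b$, and $\ell^2$ is $1$-Lipschitz. Set $s_0=0$, $\ell_k=\ell(s_k)$, $s_{k+1}=s_k+\ell_k^2/2$ and $I_k=[s_k,s_{k+1}]$. On the block $I_k$ we have $\ell_k^2/2\le\ell^2\le3\ell_k^2/2$. Let
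\[
A(t)=\int_0^t\ell(s)^{-3}ds,\qquad\chi(t)=\ell(t)^{-3}e^{-A(t)}.
\]
Note that $A(s_{k+1})-A(s_k)\asymp1/\ell_k$. Also $\chi\le1$, $\int_0^\infty\chi\le1$, and $\log\chi$ is $1$-Lipschitz.

For a discrete function $M\ge\ell/2$, define
\[
E_k(M)=S_{s_k}(M)\cap\{R_{s_k}\le\ell_k\},\qquad m_k(M)=\bP(E_k(M)),
\]
so that $m_0(M)=1$. Let $q_M(t,r)$ be the probability that $R$, started from $r$ at time $t$, satisfies $R_s\le M(s)$ for all $s>t$.

\begin{Lemma}\label{harnack}
Let $M\ge\ell/2$ be discrete and let $t\in I_k$.
\begin{itemize}
\item[(i)] We have $m_{k+1}(M)\asymp m_k(M)$ and $\bP(S_t(M),R_t\le\ell_k)\le Cm_k(M)$.
\item[(ii)] If $k\ge1$, the density of $W_t$ on $S_t(M)$ is at most $C\ell_k^{-3}m_k(M)$.
\item[(iii)] We have $q_M(t,0)\le Cq_M(s_k,r)$ for $r\le\ell_k/8$, and $m_k(M)q_M(t,0)\le Cq_M(0,0)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $D$ be the ball of radius $\ell_k/8$ around the origin. On $I_k\cup I_{k+1}$ we have $M\ge\ell_k/4$, so a path staying in $2D$ meets all the constraints there. A radial nonincreasing function $g\geq 0$ is at most $C\ell_k^{-3}\int_Dg$ outside $D$. Hence the heat kernel $p_v$ at a time $v\asymp\ell_k^2$ satisfies
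\begin{equation}\label{smooth}
\sup(p_v*g)\le C\ell_k^{-3}\int_Dg.
\end{equation}

By \eqref{doubling}, and by keeping the path in $2D$ from time $t$ to time $s_{k+1}$,
\[
\bP(S_t(M),R_t\le\ell_k)\le8^3\,\bP(S_t(M),W_t\in D)\le Cm_{k+1}(M).
\]
Taking $t=s_k$ gives $m_k\le Cm_{k+1}$. Next apply \eqref{smooth} to the density of $W_{s_k}$ on $S_{s_k}(M)$, or to the Dirac mass if $k=0$. It shows that, at any time in $I_{k+1}$, the density of $W$ on $S_{s_k}(M)$ is at most $C\ell_k^{-3}m_k$. This gives $m_{k+1}\le Cm_k$, and completes (i) and (ii).

For (iii), let $g(w)=q_M(s_{k+2},|w|)$. By (T2) and \eqref{smooth}, $q_M(t,0)\le C\ell_k^{-3}\int_Dg$. Brownian motion started in $D$ at time $s_k$ and killed outside $2D$ has density at least $c\ell_k^{-3}$ on $D$ at time $s_{k+2}$. This proves the first inequality. For the second, the Markov property gives $q_M(0,0)\ge c\,q_M(t,0)\bP(S_{s_k}(M),W_{s_k}\in D)$, and we conclude by \eqref{doubling}.
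\end{proof}

\subsection{Changing the radii}

The next lemma measures the gain from widening the ball by a constant.

\begin{Lemma}\label{gain}
If $M$ is discrete and $\ell/2\le M\le L$, then $m_k(M+b/2)\ge c\,e^{cbA(s_k)}m_k(M)$ for all $k$.
\end{Lemma}

\begin{proof}
Let $a=b/2$ and $r=b/8$. Let $E'$ be the tube obtained by adding $a$ to all the radii of $E_k(M)$. By (T2), $\bP_{r+a}(E')\le\bP(E')\le8m_k(M+a)$. Recall that, for a one-dimensional Brownian motion $B$ and a functional $G\geq0$ of paths on $[0,t]$,
\begin{equation}\label{htrans}
\bE_r[G(R)]=r^{-1}E\big[(r+B_t)G(r+B);\ r+B>0\text{ on }[0,t]\big].
\end{equation}
Using this from $r+a$ and from $r$, and then Lemma \ref{harnack}(iii) at time $0$ for the radii defining $E_k(M)$, we get
\[
\bP_{r+a}(E',\,R>a\text{ on }[0,s_k])\ge\frac r{r+a}\,\bP_r(E_k(M))\ge c\,m_k(M).
\]
With $\nu=\bP_{r+a}(\,\cdot\mid E')$, it therefore suffices to prove that
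\begin{equation}\label{avoid}
\nu(R>a\text{ on }[0,s_k])\le Ce^{-cbA(s_k)}.
\end{equation}

Go through the times $s\in F\cap[0,s_k]$ in order of increasing $L(s)$. Retain $s$ if the interval $[s,s+L(s)^2]$ is disjoint from the intervals of the times already retained. Call the resulting set $F'$. For each $s\in F\cap[0,s_k]$ there is $s'\in F'$ with $L(s')\le L(s)$ and $|s-s'|\le L(s)^2$. Hence, for $t\le s_k$,
\[
\ell(t)^{-3}\le(b^2+t)^{-3/2}+(b^2+s_k-t)^{-3/2}+2^{3/2}\sum_{s\in F'}\big(L(s)^2+|t-s|\big)^{-3/2}.
\]
Integration gives $A(s_k)\le C/b+C\sum_{s\in F'}1/L(s)$. This remains true if we remove the largest element of $F'$, and the remaining intervals then lie in $[0,s_k]$.

Let $s$ be one of the remaining times. Under $\nu$ we have $R_s\le2L(s)$, and given the past, the future is a Bessel process conditioned on a tube. By (T3), its probability of going below $a$ during $[s,s+L(s)^2]$ is at least that of the unconditioned process. Starting from $\rho\in(a,2L(s)]$, the latter probability is
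\[
\frac a\rho\,P\big(|B_1|\ge(\rho-a)/L(s)\big)\ge\frac{ca}{L(s)},
\]
and starting from $\rho\le a$ it is $1$. Multiplying over the disjoint intervals proves \eqref{avoid}.
\end{proof}

We also need to shrink the radii. For $t\in F$, put $L^\circ(t)=(1-1/\ell_j)L(t)$, where $j$ is the least index with $t\in I_j$, and put $L^\circ=\infty$ off $F$. Then, at each time $s_j\le T$, replace $L^\circ(s_j)$ by its minimum with $\ell_j^2$. The function $L^\circ$ is discrete and $\ell/2\le L^\circ\le L$.

\begin{Lemma}\label{shrink}
We have $m_k(L^\circ)\ge e^{-CA(s_k)}m_k(L)$ for all $k$.
\end{Lemma}

\begin{proof}
Let $\mu=\bP(\,\cdot\mid E_k(L))$ and $H_j(u)=\{R_t\le(1-u)L(t)\text{ for all }t\in F\cap I_j\}$. By (T3),
\[
\frac{m_k(L^\circ)}{m_k(L)}\ge\prod_{j<k}\mu\big(H_j(1/\ell_j)\big)\,\mu(R_{s_j}\le\ell_j^2).
\]
We show that each factor is at least $e^{-C/\ell_j}$.

There is a time $s\le s_k$ with $|s-s_j|\le\ell_j^2$ such that $R_s\le\ell_j$ on $E_k(L)$. Indeed, if $\ell_j^2=b^2+s_j$, take $s=0$. If the minimum defining $\ell_j$ is attained in $F\cap[0,s_k]$, take the minimizer. If it is attained after $s_k$, then $\ell_k\le\ell_j$ and we take $s=s_k$. Lemma \ref{incr}, applied to the increment between $s$ and $s_j$, now gives
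\[
\mu\big(R_{s_j}>(1+u)\ell_j\big)\le e^{3/2-u^2/4}\qquad(u\ge0).
\]
Taking $u=\ell_j-1$ handles the second factor.

Taking $u=3$ and using \eqref{doubling} gives $\mu(R_{s_j}\le\ell_j/8)\ge c$. Since $L/2\ge\ell_j/4$ on $I_j$, the Markov property at time $s_j$ and (T3) then give $\mu(H_j(1/2))\ge c$. By (T1), the function $u\mapsto\log\mu(H_j(u))$ is concave, and it vanishes at $0$. Hence $\mu(H_j(1/\ell_j))\ge c^{2/\ell_j}$.
\end{proof}

\subsection{The wall}\label{secwall}

Define the wall $h$ by $h(s_k)=-\frac1{\sqrt2}\log m_k(L)$ and linear interpolation. Then $h(0)=0$, and Lemma \ref{harnack}(i) gives $|h'|\le C\ell_k^{-2}$ on $I_k$. For $t\in F\cap I_k$, the same lemma and \eqref{doubling} give
\[
m_{k+1}(L)\le\bP(S_t(L))\le C\max\{1,L(t)/\ell_k\}^3m_k(L).
\]
Since $\frac3{\sqrt2}\log u\le u$, it follows that $J_t(L)-C\le h(t)\le J_t(L)+C+L(t)/\ell_k$. Put
\[
M^-=L-b/2,\qquad M^+=L^\circ+b/2,\qquad q=q_{M^+}.
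\]
Then, for $t\in F$,
\begin{equation}\label{sandwich}
M^+(t)+h(t)-C-b/2\ \le\ L(t)+J_t(L)\ \le\ M^-(t)+h(t)+C+b/2.
\end{equation}

For a path $Z$, let $\Gamma_t(Z)=\exp\big(\int_0^th'\,dZ+\frac12\int_0^th'^2ds\big)$. The first integral is a finite sum. Let $V$ be a Brownian motion with drift $\sqrt2$, and let $Z=r+V-h$ with $r>0$. By Girsanov's theorem and \eqref{htrans},
\begin{equation}\label{change}
E\big[G(Z);\,Z>0\text{ on }[0,t]\big]=e^{-t}\,\bE_r\Big[\frac r{R_t}e^{\sqrt2(R_t+h(t)-r)}\,\Gamma_t(R)^{-1}G(R)\Big].
\end{equation}

\begin{Lemma}\label{key}
The constant $b$ can be chosen so that $|h'|\le1/10$ and, for all $r>0$ and $t'\ge t\ge s_1$,
\begin{align}
e^{\sqrt2h(t)}\,\bE_r\big[R_t^{-1}e^{-R_t/4}\Gamma_t(R)^{-1};S_t(M^-)\big]&\le C\chi(t),\label{key1}\\
q(t',0)^2e^{-\sqrt2h(t)}\,\bE_r\big[R_t^{-1}e^{-R_t/4}\Gamma_t(R);S_t(M^+)\big]&\le Ce^{C(t'-t)}q(0,0)^2\chi(t).\label{key2}
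\end{align}
\end{Lemma}

\begin{proof}
Let $t\in I_k$ with $k\ge1$, and let $\Delta_j$ be the increment of $W$ over $I_j\cap[0,t]$. The increment of $R$ over this interval is at most $|\Delta_j|$ in absolute value, so
\[
|\log\Gamma_t(R)|\le C\sum_{j\le k}\frac{1+|\Delta_j|}{\ell_j^2}\le\sum_{j\le k}\frac1{\ell_j}\Big(C+\frac{|\Delta_j|^2}{\ell_j^2}\Big).
\]
For $M=M^\pm$, the variable $R_t^{-1}e^{-R_t/4}\ind_{S_t(M)}$ is a mixture of indicators of tubes. By Lemmas \ref{incr} and \ref{harnack}(ii), the expectations in \eqref{key1} and \eqref{key2} are therefore at most $Ce^{CA(t)}\ell_k^{-3}m_k(M)$. Lemma \ref{harnack} also gives
\[
e^{-\sqrt2h(t)}\asymp m_k(L),\qquad q(t',0)\le Ce^{C(t'-t)}\frac{q(0,0)}{m_k(M^+)}.
\]
By Lemmas \ref{gain} and \ref{shrink}, both $m_k(M^-)/m_k(L)$ and $m_k(L)/m_k(M^+)$ are at most $Ce^{(C-cb)A(t)}$. This gives both bounds with $\ell_k^{-3}e^{(C-cb)A(t)}$ in place of $\chi(t)$. The constants do not depend on $b$, so we may take $b$ large enough that $C-cb\le-1$ and $|h'|\le1/10$.
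\end{proof}

We now fix $b$. From here on, constants may also depend on $d$, $K$ and $\alpha$.

\section{Moment estimates for the field}\label{secmom}

\subsection{Fluctuations inside a small cube}

The confinement events have very small probability, so the local fluctuations of the field must be controlled on these events. We do this by tilting the Gaussian measure.

Let $G_j\geq0$, for real $j\ge1$, be functionals of a centred Gaussian family, with $E[G_j]\le pe^{\gamma j}$. Call a linear combination $\eta$ of the family \emph{tame} if $E[\eta^2]\le1$ and if, for every real $v$, shifting each variable $Y$ of the family by $v\,\mathrm{Cov}(\eta,Y)$ turns $G_j$ into a functional that is at most $G_{j+|v|}$.

\begin{Lemma}\label{chain}
Let $D$ be a continuous field on $[0,1]^m$ and let $\delta>0$. Suppose that all the variables $D(u)$ and $(D(u)-D(u'))/\|u-u'\|^\delta$ are tame. Then, for $j\ge1$ and $v\ge0$,
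\[
E\big[G_j;\ \sup|D|\ge v\big]\le Cpe^{\gamma j-cv^2},
\]
with constants depending only on $m$, $\delta$ and $\gamma$.
\end{Lemma}

\begin{proof}
The measure $\nu=p^{-1}e^{-\gamma j}G_j\cdot P$ has mass at most one. For tame $\eta$, the Cameron--Martin formula gives $E[G_je^{\pm v\eta}]\le e^{v^2/2}E[G_{j+v}]$. Hence $\nu(|\eta|\ge v)\le2e^{\gamma v-v^2/2}\le Ce^{-v^2/4}$. If $\sup|D|\ge v$, then either $|D(0)|\ge v/2$ or, for some $i\ge0$, an increment between neighbours in the grid of mesh $2^{-i}$ exceeds $cv(i+1)2^{-\delta i}$. A union bound under $\nu$ proves the claim for large $v$, and for bounded $v$ it is trivial.
\end{proof}

Let $\delta=\alpha/8$. For an integer $n\geq1$ and a Borel functional $G\ge0$ of continuous paths on $[0,n]$, define the universally measurable functionals
\[
G_j(\varphi)=\sup\big\{G(\varphi'):|\varphi'(t)-\varphi(t)|\le je^{-\delta(n-t)}\text{ for all }t\le n\big\}.
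\]

\begin{Lemma}\label{local}
Let $X$ be a log-correlated field and let $Q\subset[0,1]^d$ be a cube of volume at most $e^{-n}$. If $E[G_j(V)]\le pe^{\gamma j}$ for all $j\ge1$, then $E[\sup_{x\in Q}G(V(x))]\le C_\gamma\,p$.
\end{Lemma}

\begin{proof}
Fix $y\in Q$ and put $D(t,x)=X_t(x)-X_t(y)$. Note that $t_{xy}\ge n$ for $x\in Q$. For an integer $0\le i<n$, consider $D$ on $[n-i-1,n-i]\times Q$, which we rescale to the unit cube. By (A1), for $s\le n$,
\[
\mathrm{Var}\,D(t,x)\le Ce^{-\alpha i},\qquad|\mathrm{Cov}(D(t,x),X_s(y))|\le Ce^{-\alpha\max\{i,\,n-s\}}.
\]
Let $\eta=D(t,x)-D(t',x')$, where the two points are at rescaled distance $\rho$. Then $\eta$ obeys the same two bounds, and also
\[
\mathrm{Var}\,\eta\le C\rho^\alpha,\qquad|\mathrm{Cov}(\eta,X_s(y))|\le C\rho^{\alpha/2}.
\]
For the last bound, the only delicate term is the covariance of $X_t(x)-X_{t'}(x')$ with $X_s(y)$. Write $X_s(y)=X_s(x)-D(s,x)$, and use (A1) for the first part and the Cauchy--Schwarz inequality for the second.

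Taking geometric means, $\eta$ has standard deviation at most $Ce^{-2\delta i}\rho^\delta$, and its covariance with $X_s(y)$ is at most $Ce^{-2\delta i}\rho^\delta e^{-\delta(n-s)}$ in absolute value. So Lemma \ref{chain} applies to $ce^{2\delta i}D$ and the functionals $G_j(V(y))$. With $\Delta=\sup_{t\le n,\,x\in Q}e^{\delta(n-t)}|D(t,x)|$, we obtain for $j\ge2$
\[
E\big[G_j(V(y));\ \Delta\ge j-1\big]\le Cpe^{\gamma j}\sum_{i\ge0}\exp(-ce^{2\delta i}j^2).
\]
On $\{\Delta\le j\}$ we have $\sup_{x\in Q}G(V(x))\le G_j(V(y))$. Summing over integers $j\ge1$ completes the proof.
\end{proof}

Covering $[0,1]^d$ by small cubes, we see that the hypothesis of Lemma \ref{local} implies
\begin{equation}\label{union}
E\Big[\sup_xG(V(x))\Big]\le C_\gamma\,e^np.
\end{equation}
For BBM, \eqref{union} is immediate from the many-to-one lemma.

\subsection{Paths reaching the wall and proof of Proposition \ref{first}}

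Let $Z_t(x)=r+V_t(x)-h(t)$, with $r=z-C_1$. By \eqref{sandwich}, we can choose the constant $C_1$ so that any $x$ as in the proposition satisfies $Z(x)\le M^--1$. We may assume $r>b$. Since $M^-(T)<b$, the path $Z(x)$ must reach $b$. So for some integer $n\ge1$ it satisfies
\begin{equation}\label{hit}
b\le Z\le M^--1\text{ on }[0,n-1],\qquad\min_{[n-1,n]}Z\le b.
\end{equation}
Let $G$ be the indicator of \eqref{hit}, as a functional of $V$.

Fix $j\ge1$. Let $t=n-1-\delta^{-1}\log j$ if this number is at least $s_1=b^2/2$, and let $t=0$ otherwise. In both cases $n-t\le C(1+\log j)$. If $G_j(V)=1$, then $\min_{[t,n]}Z\le b+j$. By Doob's inequality, the conditional probability of this, given the path up to time $t$, is at most
\[
e^{2(b+j-Z_t)+C(n-t)}\le e^{Cj}e^{-2Z_t}.
\]
When $t\ge s_1$, the event $G_j(V)=1$ also implies $0<Z\le M^-$ on $[0,t]$. Since $2-\sqrt2>1/4$, equations \eqref{change} and \eqref{key1} give
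\[
E[G_j(V)]\le e^{Cj}e^{-t}re^{-\sqrt2r}\chi(t).
\]
This also holds when $t=0$, because $Z_0=r$ and $\chi(0)=b^{-3}$. As $\log\chi$ is Lipschitz, we may replace $t$ by $n$ on the right after increasing $C$. By \eqref{union}, the probability that some $x$ satisfies \eqref{hit} is at most $Cre^{-\sqrt2r}\chi(n)$. Since $\sum_n\chi(n)\le C$, the proposition follows. \qed

\subsection{Second moment estimate and proof of Proposition \ref{second}}

Let $Z=1+V-h$ and, for $t\le T$,
\[
\cW_t^0=e^{t-\sqrt2V_t}Z_t\,\Gamma_t(Z)\,\ind\{0<Z\le M^+\text{ on }[0,t]\},\qquad\cW_t=\cW_t^0\,q(t,Z_t).
\]
By \eqref{change}, $(\cW_t)$ is a martingale in the filtration of $V$. Its mean is $q(0,1)$, which is at least $cq(0,0)$ by Lemma \ref{harnack}(iii). If $\cW_T>0$, then \eqref{sandwich} shows that $V$ satisfies the constraints in the proposition.

Let $t\le t'\le T$ with $t'-t\le2K$. Sum $\int_t^{t'}h'\,dZ$ by parts. On $\{\cW_{t'}^0>0\}$, each of the boundedly many times $s_k\in(t,t')$ contributes at most $C\ell_k^{-2}M^+(s_k)\le C$, by the definition of $L^\circ$. The two endpoints contribute at most $(Z_t+Z_{t'})/10$. Therefore
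\[
\cW^0_{t'}\le U:=Ce^{t-\sqrt2h(t)}\,\Gamma_t(Z)\,e^{Z_t/10-Z_{t'}}\,\ind\{0<Z\le M^+\text{ on }[0,t]\}.
\]
The variable $U$ does not involve the path at times in $(t,t')$. The conditional mean of $e^{-2Z_{t'}}$ given the path up to time $t$ is at most $Ce^{-2Z_t}$. Since $9/5-\sqrt2>1/4$, equations \eqref{change} and \eqref{key2} give, for $t\ge s_1$,
\begin{equation}\label{U2}
q(t',0)^2E[U^2]\le Cq(0,0)^2e^t\chi(t).
\end{equation}
This also holds for $t<s_1$, because then $E[U^2]\le C$, $\chi(t)\ge c$ and $q(t',0)\le Cq(0,0)$. In particular, taking $t'=t$,
\begin{equation}\label{W2}
E[\cW_t^2]\le Cq(0,0)^2e^t\chi(t).
\end{equation}

For a log-correlated field, let $Y=\int_{[0,1]^d}\cW_T(x)\,dx$. Given $x$ and $y$, put $t=\max\{t_{xy}-K,0\}$ and $t'=t_{xy}+K$. The pairs with $t'>T$ have measure at most $Ce^{-T}$. By \eqref{W2} and the Cauchy--Schwarz inequality, they contribute at most $Cq(0,0)^2$ to $E[Y^2]$.

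Suppose $t'\le T$. By (A2), the following three Gaussian families are pairwise uncorrelated, and so independent: the increments of $X(x)$ after $t'$, the increments of $X(y)$ after $t'$, and the values of both paths on $[0,t]\cup\{t'\}$. On $\{\cW^0_{t'}>0\}$, the ratio $\cW_T/\cW^0_{t'}$ is a function of $Z_{t'}$ and the later increments. Its mean over those increments is $q(t',Z_{t'})\le q(t',0)$. Bounding $\cW_{t'}^0$ by $U$ and then integrating out the increments, we get from \eqref{U2}
\[
E[\cW_T(x)\cW_T(y)]\le q(t',0)^2E[U(x)U(y)]\le Cq(0,0)^2e^t\chi(t).
\]
The pairs with $t\in[n,n+1)$ have measure at most $Ce^{-n}$. Hence $E[Y^2]\le Cq(0,0)^2$, and $P(Y>0)\ge E[Y]^2/E[Y^2]\ge c$.

For BBM, let $Y$ be $e^{-T}$ times the sum of $\cW_T$ over the particles alive at time $T$. Then $E[Y]=q(0,1)$, and the many-to-two lemma gives $E[Y^2]=e^{-T}E[\cW_T^2]+2\int_0^Te^{-t}E[\cW_t^2]dt$. We conclude by \eqref{W2}. \qed

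\section{Proofs of main results}\label{secmain}

\subsection{Proof of Theorem \ref{tight}}

Suppose first that $f$ is discrete, and finite at the times $t_1<\dots<t_m$.

\emph{The lower tail.} Let $\lambda<\Lambda(f)$. Starting from $L\equiv\infty$, choose $L(t_1),L(t_2),\dots$ in turn. Once the earlier values are fixed, $L(t_i)+J_{t_i}(L)$ is a continuous function of $L(t_i)\in[b,\infty)$ that tends to infinity. If its value at $b$ is at least $\lambda+f(t_i)$, set $L(t_i)=b$ and stop. Otherwise, choose $L(t_i)>b$ so that it equals $\lambda+f(t_i)$. The procedure must stop, since otherwise $L$ would be admissible for $\lambda+f$. We then have $\lambda+f\le L+J(L)$, and Proposition \ref{first} gives $P(\cL(f)\le\lambda-z)\le C(1+z)e^{-\sqrt2z}$. This proves the first bound in \eqref{tails}.

\emph{The upper tail.} Let $\lambda>\Lambda(f)$ and let $L$ be admissible for $\lambda+f$. We may take $L$ discrete. Note that $\lambda+f\ge0$. Let $z\ge4$ and $n=\lfloor z/4\rfloor$. Applying \eqref{union} to $G(V)=\exp(\max_{t\le n}V_t)$, whose mean is at most $2e^{2n}$, we get
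\begin{equation}\label{past}
P\big(V_t(x)>z\text{ for some $x$ and some }t\le n\big)\le Ce^{3n-z}\le Ce^{-z/4}.
\end{equation}
If $t_m\le n$, this is enough. Otherwise, let $L_1=L(n+\cdot)+b$. By the Markov property and (T2), $J_t(L_1)\le J_{n+t}(L)$. So $L_1$ is admissible for $\lambda+b+f(n+\cdot)$.

Choose at least $ce^n$ cubes of side $e^{-(n+K)/d}$ at mutual distances at least $e^{-(n-K)/d}$. By (A2), the restrictions of $X_{n+\cdot}-X_n$ to these cubes are independent. After rescaling to $[0,1]^d$, each satisfies (A1) and (A2) with $4K$ in place of $K$. By Proposition \ref{second}, each cube has probability at least $c$ of containing a point $x$ with
\[
V_{n+t}(x)-V_n(x)\le\lambda+C+f(n+t)\qquad\text{for all }t\ge0.
\]
So such a point exists with probability at least $1-Ce^{-n}$. For BBM we reach the same conclusion by using the particles alive at time $n$, whose number is geometric with mean $e^n$. Together with \eqref{past}, this gives $P(\cL(f)>\lambda+C+z)\le Ce^{-z/4}$.

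\emph{General barriers.} For a nonempty finite set $F\subset\{f<\infty\}$, let $f_F$ equal $f$ on $F$ and $\infty$ elsewhere. We claim that $\Lambda(f)=\sup_F\Lambda(f_F)$. The inequality $\ge$ is clear. Let $\lambda>\sup_F\Lambda(f_F)$, and let $\mathcal A_F$ be the set of $L\in[0,\infty]^{\{f<\infty\}}$ such that
\[
\bP\big(R_s\le L(s)\text{ for all }s\in F\cap[0,t]\big)\ge e^{\sqrt2(L(t)-\lambda-f(t))}\qquad\text{for all }t\in F.
\]
These sets are nonempty and decrease as $F$ grows. They are closed in the product topology, because the left side is upper semicontinuous in $L$. By Tychonoff's theorem they have a common element $L$, which we extend by $\infty$. The event $S_t(L)$ is an intersection of closed subsets of a separable path space, so countably many of its constraints suffice to define it. Hence $L$ is admissible for $\lambda+f$, which proves the claim.

Now choose increasing finite sets $F_n$ such that $\Lambda(f_{F_n})\to\Lambda(f)$ and the graph of $f$ over $\bigcup_n F_n$ is dense in its graph over $\{f<\infty\}$. The continuous functions $x\mapsto\max_{t\in F_n}(V_t(x)-f(t))$ increase to $\sup_t(V_t(x)-f(t))$. By compactness, their minima $\cL(f_{F_n})$ increase to $\cL(f)$. The bounds \eqref{tails} for $f_{F_n}$ are uniform in $n$, so both assertions of the theorem follow. \qed

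\subsection{Proof of Theorem \ref{limit}}\label{seclimit}

Let $X^*$ be a field with covariance \eqref{star}. Put $V^*_t=\sqrt2t-X^*_t$ and $\cF_s=\sigma(X^*_t,\,t\le s)$. We use the following results of Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV}. For each bounded open set $O$, almost surely,
\begin{equation}\label{drsv}
\inf_{t\ge0,\,x\in O}V^*_t(x)>-\infty,\qquad\int_Oe^{t-\sqrt2V_t^*}dx\to0,\qquad\int_OV_t^*e^{t-\sqrt2V_t^*}dx\to\cZ^*(O)
\end{equation}
as $t\to\infty$, where $\cZ^*$ is a locally finite random measure with full support and no atoms.

When $X$ is star-scale invariant, we take $X^*=\tilde X=X$ and $g=\phi=0$. For the free field, we take any such $X^*$ with $d=2$, and let $X^*_\infty$ be the limit of $X^*_t$ as a random distribution. Let $g$ be an independent smooth centred Gaussian field with $g(0)=0$ and
\[
E\big[(g(x)-g(y))^2\big]=2\int_{-\infty}^0\big(1-\varrho(e^{r/2}(x-y))\big)dr.
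\]
Modulo constants, $X^*_\infty+g$ has covariance $-2\log|x-y|$. Harmonic terms cancel in \eqref{gff}, so we may take $\sqrt2\Phi=X^*_\infty+g$ there. Let $\tilde X_t(x)$ and $g_t(x)$ be the averages of $X_\infty^*$ and $g$ over the circle of radius $4e^{-t/2}$ around $x$. Then
\[
X_t-\tilde X_t=g_t-g_0-\tilde X_0\ \longrightarrow\ \phi:=g-g_0-\tilde X_0
\]
locally uniformly as $t\to\infty$. In both cases the critical chaos of $X$ is $\cZ=e^{\sqrt2\phi}\cZ^*$, as in \cite{JSW}. Its normalization only affects $\lambda_n$ by a constant. In this subsection, constants may depend on $\varrho$.

\medskip
\emph{Step 1: the lower tail for $\tilde X$.} Let $\tilde\cL(f)$ be defined as $\cL(f)$, with $\tilde X$ in place of $X$. We claim that it also satisfies the first bound in \eqref{tails}. Only the free field needs an argument. Since $g$ is independent of $\tilde X$, there is a constant $C_2$ such that
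\[
P\big(\tilde\cL(f)\le\Lambda(f)-z\big)\le2P\Big(\cL(f)\le\Lambda(f)-z+C_2+\sup_{[0,1]^2}|\tilde X_0|\Big).
\]
Let $G_j=\ind\{\cL(f)\le\Lambda(f)-z+C_2+j\}$. By Theorem \ref{tight}, $E[G_j]\le C(1+z)e^{-\sqrt2(z-j)}$. The covariance of $\tilde X_0(x)$ with $X^*_\infty(y)$ is a bounded Lipschitz function of $x-y$. A shift of $X$ changes $\cL(f)$ by at most its supremum norm. So Lemma \ref{chain} applies to $c\tilde X_0$ with exponent $1/2$. Summing $E[G_j;\sup|\tilde X_0|\ge j-1]$ over $j\geq1$ proves the claim.

\medskip
\emph{Step 2: removing the early constraints.} Adding constants to the barriers, assume $\Lambda(f_n)=0$. By \eqref{recede}, we can choose $\tau_n\to\infty$ so slowly that $\sup_{x}\sup_{t\le\tau_n}(V_t(x)-f_n(t))\to-\infty$ in probability. The sequence $\cL(f_n)$ is tight. So, with probability tending to one, it is unchanged if we set $f_n=\infty$ on $[0,\tau_n]$. By Theorem \ref{tight}, this changes $\Lambda(f_n)$ by $O(1)$. We may therefore assume both $\Lambda(f_n)=0$ and $f_n=\infty$ on $[0,\tau_n]$.

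The heat kernel at time $\tau_n$ is at least $(1-s/\tau_n)^{3/2}$ times the heat kernel at time $\tau_n-s$. So if $L=\infty$ on $[0,\tau_n-s]$, delaying $L$ by $s$ increases $J(L)$ by at most $-\kappa\log(1-s/\tau_n)$. Hence
\begin{equation}\label{shifted}
\liminf_{n\to\infty}\Lambda(f_n(s+\cdot))\ge0\qquad\text{for every }s\ge0.
\end{equation}

\medskip
\emph{Step 3: a subsequential limit.} For $x\in\R^d$, let
\[
\xi_n(x)=\sup_t\big(\sqrt2t-\tilde X_t(x)-f_n(t)\big),\qquad\text{so that}\qquad\cL(f_n)=\min_{[0,1]^d}(\xi_n-\phi)+o(1).
\]
Give the lower semicontinuous functions $\R^d\to[-\infty,\infty]$ the topology of epi-convergence \cite[Chapter 7]{RW}. This space is compact and metrizable. The infimum over an open set is upper semicontinuous on it, and the infimum over a compact set is lower semicontinuous. Restriction to an open set is continuous, and addition of a continuous function is jointly continuous. Pass to any subsequence along which $(X^*,g,\phi,\xi_n)$ converges in law, and call the limit $(X^*,g,\phi,\xi)$. Then $g$ is independent of $(X^*,\xi)$. Put $\xi^s=\xi-V^*_s$. For every $s\ge0$:
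\begin{itemize}
\item[(a)] The pair $(X^*_{s+\cdot}-X^*_s,\xi^s)$ is independent of $\cF_s$, and its law is translation invariant.
\item[(b)] The restrictions of $\xi^s$ to open sets at mutual distances greater than $Ce^{-s/d}$ are independent.
\item[(c)] For cubes $Q$ of volume at most $e^{-s}$ and $z\in\R$, we have $P(\inf_Q\xi^s\le-z)\le C(1+|z|)e^{-\sqrt2z}$.
\end{itemize}
To see this, recall that only times $t>\tau_n$ matter. Up to an error tending to zero locally uniformly, $\xi_n-V_s^*$ is therefore a function of the fine field $X^*_{s+\cdot}-X_s^*$ in a shrinking neighbourhood of each point. The fine field is stationary, is independent of $\cF_s$, and has range $Ce^{-s/d}$. These properties pass to the limit, giving (a) and (b). After dilation by $e^{s/d}$, this function of the fine field has the law of $\xi_n$ with the barrier $f_n(s+\cdot)$. So Step 1 and \eqref{shifted}, applied on a slightly larger open cube, give (c), with $C$ independent of $s$.

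\medskip
\emph{Step 4: the truncated intensity is finite.} For $\theta\in\R$ and $r>0$, consider the stationary random closed set
\[
\Sigma_\theta(s,r)=\big\{x:\ r+\xi^s(x)\le\theta,\ \ r+V^*_t(x)-V^*_s(x)\ge0\text{ for all }t\ge s\big\}.
\]
Let $\iota_\theta(s,r)$ be its expected number of points per unit volume. We claim that
\begin{equation}\label{iota}
\iota_\theta(s,r)\le C_\theta(1+r)e^{s-\sqrt2r}.
\end{equation}
The proof uses only (a) and (c), so by scaling we may take $s=0$. Let $Q$ be a closed cube of volume at most $e^{-n}$. By (a) and (c) at time $n$, the conditional probability given $\cF_n$ that $\Sigma_\theta(0,r)$ meets $Q$ is at most $\sup_{x\in Q}G(V^*(x))$, where
\[
G(V)=C_\theta(1+r+V_n)e^{-\sqrt2(r+V_n)}\,\ind\{r+V\ge0\text{ on }[0,n]\}.
\]
Let $t=\max\{n-\delta^{-1}\log j,0\}$. Girsanov's theorem and optional stopping give
\begin{align*}
E[G_j(V)]&\le C_\theta e^{\sqrt2(j-r)-n}E\big[1+j+|r+B_n|;\ r+B\ge-1\text{ on }[0,t]\big]\\
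&\le C_\theta e^{2j-n}(1+r)e^{-\sqrt2r}.
\end{align*}
Cover $[0,1]^d$ by $Ce^n$ such cubes. By Lemma \ref{local}, the expected number of them that meet $\Sigma_\theta(0,r)$ is at most $C_\theta(1+r)e^{-\sqrt2r}$. Letting $n\to\infty$, Fatou's lemma gives \eqref{iota}.

\medskip
\emph{Step 5: identification of the intensity.} By \eqref{drsv} and \eqref{iota}, the set $\{\xi<\infty\}$ is countable. Fix $t>s$, and mark each of its points $x$ by $\xi^t(x)$ and $\inf_{u\ge t}(V_u^*(x)-V_t^*(x))$. By (a), this marked point process is stationary and independent of $\cF_t$. Put $\rho_u(x)=r+V_u^*(x)-V_s^*(x)$. A point $x$ lies in $\Sigma_\theta(s,r)$ exactly when $\rho(x)\ge0$ on $[s,t]$ and $x\in\Sigma_\theta(t,\rho_t(x))$. Campbell's formula therefore gives
\begin{equation}\label{campbell}
E\big[\#(\Sigma_\theta(s,r)\cap O)\mid\cF_t\big]=\int_O\iota_\theta(t,\rho_t(x))\,\ind\{\rho(x)\ge0\text{ on }[s,t]\}\,dx.
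\end{equation}
Let $w(s,r)=r^{-1}e^{\sqrt2r-s}\iota_\theta(s,r)$. Taking expectations in \eqref{campbell}, and using Girsanov's theorem and \eqref{htrans}, we find
\[
w(s,r)=\bE_r[w(t,R_{t-s})].
\]
By \eqref{iota}, $w\le C_\theta(1+1/r)$, and taking $t=s+1$ shows that $w$ is bounded. For Brownian motions started from two different space-time points, the total variation distance between their laws at time $t$ tends to zero. Hence $w$ is a constant, which we call $c(\theta)$.

Let $N_z(O)=\#\{x\in O:\xi(x)\le z\}$. Take $s=0$ and $\theta=z+r$ in \eqref{campbell}, and let $t\to\infty$. On the $\cF_\infty$-measurable event $\{V_t^*(x)\ge-r\text{ for all }t\ge0,\ x\in O\}$, martingale convergence and \eqref{drsv} give
\[
E[N_z(O)\mid\cF_\infty]=c(z+r)e^{-\sqrt2r}\cZ^*(O).
\]
These events increase with $r$ to an event of probability one, and the left side does not depend on $r$. As $z$ is arbitrary, $c(\theta)=c_*e^{\sqrt2\theta}$ for a constant $c_*\in[0,\infty)$. Thus
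\begin{equation}\label{mean}
E[N_z\mid\cF_\infty]=c_*e^{\sqrt2z}\cZ^*.
\end{equation}

\medskip
\emph{Step 6: conclusion.} Take finitely many open sets at positive distances from each other. By (a) and (b), the restrictions of $\xi$ to them are conditionally independent given $\cF_s$ for all large $s$. By martingale convergence, they are conditionally independent given $\cF_\infty$. Applying this to finite unions of rational boxes and approximating, we see that $N_z$ has conditionally independent increments. It is a simple point process, and by \eqref{mean} it has no fixed atoms under the conditional law. So it is conditionally Poisson \cite[Chapter 12]{Kallenberg}.

By stationarity, a fixed hyperplane almost surely carries no point of $\{\xi<\infty\}$ and no mass of $\cZ^*$. Approximating $\phi$ from above and below by step functions, we obtain
\[
P\Big(\min_{[0,1]^d}(\xi-\phi)>z\ \Big|\ X^*,g\Big)=\exp\Big(-c_*e^{\sqrt2z}\cZ([0,1]^d)\Big).
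\]
The infima of $\xi-\phi$ over the open and closed cubes agree almost surely, so $\cL(f_n)$ converges in law to this minimum along the subsequence. Tightness forces $c_*>0$. Hence all subsequential limits of $\cL(f_n)$ are translates of the law in the theorem, whose distribution function is continuous and strictly increasing. The theorem follows on choosing $\lambda_n$ so that the medians match. \qed

\subsection{Proof of Theorem \ref{ode}}

\begin{Lemma}\label{adiabatic}
Let $L$ be positive and absolutely continuous on $[0,t]$, and let $0<v\le t$. Then
\[
\int_v^t\frac{\omega^2ds}{L^2}-\kappa\log\frac{L(t)}{\sqrt v}-C\ \le\ J_t(L)\ \le\ \int_0^t\frac{\omega^2ds}{L^2}-\kappa\log\frac{L(t)}{L(0)}+\int_0^tL'^2ds.
\]
\end{Lemma}

\begin{proof}
The density of $W_v$ has $L^2$ norm $Cv^{-3/4}$. The semigroup killed outside the ball of radius $\rho$ has $L^2$ norm $e^{-\pi^2s/(2\rho^2)}$ at time $s$. Approximate $L$ from above by step functions, and apply the Cauchy--Schwarz inequality on the ball of radius $L(t)$. This gives
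\[
\bP(S_t(L))\le CL(t)^{3/2}v^{-3/4}\exp\Big(-\frac{\pi^2}2\int_v^t\frac{ds}{L^2}\Big),
\]
which is the lower bound.

Let $\psi$ be the principal Dirichlet eigenfunction of the unit ball, with $\int\psi^2=1$ and $\int|\nabla\psi|^2=\pi^2$. Let $U$ be the stationary diffusion with drift $\nabla\log\psi$ and density $\psi^2$. The process $L(s)U(\int_0^sL^{-2})$ satisfies the constraints of $S_t(L)$. It is a Brownian motion with drift $L^{-1}\nabla\log\psi(U)+L'U$. Since $\int w\cdot\nabla(\psi^2)\,dw=-3$, the mean square of this drift is at most $\pi^2/L^2-3L'/L+L'^2$. By Girsanov's theorem, the relative entropy of the process with respect to Brownian motion with the same initial law is at most
\[
H=\frac12\int_0^t\Big(\frac{\pi^2}{L^2}-\frac{3L'}L+L'^2\Big)ds.
\]
By Jensen's inequality, that Brownian motion gives $S_t(L)$ probability at least $e^{-H}$. By (T2), so does $\bP$, which is the upper bound.
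\end{proof}

\begin{Lemma}\label{compare}
Suppose $f$ and $L\ge3$ are finite and continuous on $[0,t_0]$, and $L(t)+J_t(L)>\lambda+f(t)$ for all $t\le t_0$. Then $\Lambda(f)\ge\lambda-L(t_0)$.
\end{Lemma}

\begin{proof}
Write $L_F$ for the function equal to $L$ on $F$ and to $\infty$ elsewhere. By continuity, for each $t\le t_0$ the strict inequality holds at $t$ with $J_t(L_F)$ in place of $J_t(L)$, for some finite $F\subset[0,t)$. It then holds near $t$ as well. By compactness, one finite set $F\ni t_0$ works for all $t\le t_0$.

Suppose $M$ is admissible for $\lambda-L(t_0)+f$. If there is a first time $t\in F$ with $M(t)>L(t)$, then \eqref{doubling} and $L\ge3$ give
\[
M(t)+J_t(M)\ge M(t)-\frac3{\sqrt2}\log\frac{M(t)}{L(t)}+J_t(L_F)\ge L(t)+J_t(L_F)>\lambda+f(t).
\]
Otherwise $M\le L$ on $F$, and $J_{t_0}(M)\ge J_{t_0}(L_F)>\lambda-L(t_0)+f(t_0)$. Both cases contradict admissibility.
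\end{proof}

\begin{proof}[Proof of Theorem \ref{ode}]
Let $L$ solve \eqref{eqode} on an interval where $L\ge3$. Put $Y=L-\kappa\log L$, so that $f'=Y'+\omega^2/L^2$ and $|L'|\le2|Y'|$. The term $Y'/L^2$ is the derivative of a bounded function of $L$. Squaring and integrating therefore gives $\cE':=\int L'^2\le C(1+\cE)$. Also
\[
L(t)+j(t)=\lambda+f(t),\qquad\text{where}\qquad j(t)=\int_0^t\frac{\omega^2ds}{L^2}-\kappa\log\frac{L(t)}\lambda.
\]
If $L>3$ up to time $T$, then Lemma \ref{adiabatic} shows that $L$, extended by $\infty$, is admissible for $\lambda+\cE'+f$. This proves the upper bound.

Now let $3<\lambda<\bar L(f)$, so that $L$ first reaches $3$ at a finite time $t_0\le T$. Put $v=\lambda^2/(4+4\cE')$. For $t\le v\wedge t_0$ we have $|L(t)-\lambda|\le\sqrt{t\cE'}\le\lambda/2$. For such $t$ it follows that $\int_0^tL^{-2}\le1$ and $j(t)\le C$. For $v\le t\le t_0$, Lemma \ref{adiabatic} gives $J_t(L)\ge j(t)-C-\kappa\log(\lambda/\sqrt v)$. So $J_t(L)>j(t)-C(1+\cE)$ on $[0,t_0]$, and Lemma \ref{compare} gives $\Lambda(f)\ge\lambda-C(1+\cE)$. This proves the lower bound when $\bar L(f)>3$. When $\bar L(f)=3$, it follows from $\Lambda(f)\ge-f(0)=0$.
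\end{proof}

\subsection{Proof of Corollary \ref{critical}}

We may assume $f(0)=0$. By Theorem \ref{tight}, we must decide whether $\Lambda(f)$ is finite. Put $s=\log t$, write a dot for $d/ds$, and let
\[
Q_{k,\theta}=\tfrac14\big(\Pi_1^{-2}+\dots+\Pi_{k-1}^{-2}+\theta\,\Pi_k^{-2}\big).
\]
The equation $\ddot y+Q_{k,\theta}\,y=0$ is classical \cite[Chapter XI]{Hartman}. For $\theta=1$ it has the solution $\Pi_k^{1/2}$. For $\theta>1$ it has the oscillating solution $\Pi_k^{1/2}\cos(\frac12\sqrt{\theta-1}\,\log_{k+1}t)$.

Let $\beta=(6\omega^2)^{1/3}=2a_c/3$, so that $f=\beta t^{1/3}(\frac32-6Q_{k,\theta})$ for large $t$. If $H=\beta t^{1/3}(\frac12+u)$ and $L=\beta t^{1/3}(1-\zeta)$ with $\zeta<1$, then
\begin{equation}\label{riccati}
H'-\frac{\omega^2}{L^2}=\beta t^{-2/3}\Big(\dot u-\frac{\zeta-u}3-\Xi(\zeta)\Big),\qquad\Xi(\zeta)=\frac{(1-\zeta)^{-2}-1-2\zeta}6.
\end{equation}
The function $\Xi$ is strictly convex, and $\Xi(\zeta)=\zeta^2/2+O(\zeta^3)$ near $0$.

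For $\theta\le1$, monotonicity allows us to take $\theta=1$. Let $u=-2\dot y/y$ with $y=\Pi_{k+1}^{1/2}$, and let $\zeta=u+6Q_{k,1}$. Then $L+H=f$, $u=O(1/s)$ and $\dot u=u^2/2+2Q_{k+1,1}$. The bracket in \eqref{riccati} equals $\frac12\Pi_{k+1}^{-2}+O(s^{-3})$, which is positive for large $s$. Extend $L$ from large times to a smooth function $L\ge1$ on $[0,\infty)$. Then $L(t)+\int_0^t\omega^2L^{-2}\le f(t)+C$ and $\int_0^\infty L'^2<\infty$. By Lemma \ref{adiabatic}, $\Lambda(f)<\infty$.

Let $\theta>1$, and suppose $\Lambda(f)<\infty$. By Theorem \ref{ode}, equation \eqref{eqode} has a global solution $L>3$. Put $H(t)=\int_0^t\omega^2L^{-2}$. Then $L+H=f+O(\log t)$, so $\zeta-u=6Q_{k,\theta}+O(se^{-s/3})$, which is eventually positive and tends to zero. By \eqref{riccati},
\[
\dot u=\frac{\zeta-u}3+\Xi(\zeta).
\]
Thus $u$ is eventually increasing and less than $1$. Its limit must be $0$, since otherwise $\dot u$ would stay bounded away from zero. For large $s$ we then have $u<0$ and $\dot u\ge(\zeta-u+\zeta^2)/3\ge u^2/3$, which forces $u=O(1/s)$. Consequently $\dot u=u^2/2+2Q_{k,\theta}+O(s^{-3})$. Fix $\theta'\in(1,\theta)$. The positive function $y=\exp(-\frac12\int u\,ds)$ satisfies $\ddot y+Q_{k,\theta'}\,y\le0$ for large $s$. This contradicts Sturm's comparison theorem, because the equation with parameter $\theta'$ has an oscillating solution. \qed

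\end{document}
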